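\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem}{Commensurator Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\G}{\Gamma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\depth}{depth}

\begin{document}

\title[Lattices with dense commensurator]{Uniform lattices of right-angled buildings with dense commensurator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a locally finite regular right-angled building. Haglund and Kubena--Thomas proved that the standard uniform lattice $\G_0$, a graph product of finite groups, has dense commensurator in $\Aut(X)$. We determine all type-preserving uniform lattices with this property. Up to conjugacy they are exactly the lattices commensurable to $\G_0$, and all the others have nowhere dense commensurator. This is an analogue of Margulis's criterion for arithmeticity, and it needs no assumption of hyperbolicity, thickness or separability. The proof combines a parity obstruction with a sequence of Dehn fillings of residues. As an application, we exhibit a uniform lattice of a thick irreducible building whose commensurator is neither discrete nor dense.
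\end{abstract}

\maketitle

\section*{Introduction}

The \emph{commensurator} $\Comm_G(\G)$ of a subgroup $\G\le G$ consists of those $g\in G$ for which $\G$ and $g\G g^{-1}$ are \emph{commensurable}, that is, share a subgroup of finite index. For irreducible lattices in connected semisimple Lie groups with trivial center and without compact factors, Margulis~\cite{M} showed that density of the commensurator characterizes arithmeticity. This criterion has two halves. The lattices arising from one explicit construction have dense commensurators, and no other lattices do.

For right-angled buildings the first half is known. Let $X$ be a locally finite regular right-angled building, let $G=\Aut(X)$, and let $G_0=\Aut_0(X)$ be the group of type-preserving automorphisms. The \emph{standard uniform lattice} $\G_0\le G_0$ is a graph product of finite cyclic groups acting simply transitively on the chambers. The Density Theorem of Kubena--Thomas~\cite{KT}, obtained independently by Haglund~\cite{H2}, says that $\Comm_G(\G_0)$ is dense in $G$.

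We prove the second half for type-preserving uniform lattices. A residue of $X$ whose type is a union of two disjoint commuting sets is a product of two buildings. Call a uniform lattice $\G\le G_0$ \emph{locally reducible} if the stabilizer in $\G$ of every such product has discrete image in the automorphism group of each factor. Our main result is:

\begin{maintheorem}
Let $X$ be a locally finite regular right-angled building and let $\G$ be a uniform lattice in $G_0$. The following are equivalent.
\begin{enumerate}
\item\label{m:G} $\Comm_G(\G)$ is dense in $G$.
\item\label{m:G0} $\Comm_{G_0}(\G)$ is dense in $G_0$.
\item\label{m:open} The closure of $\Comm_G(\G)$ contains a nonempty open subset of $G_0$.
\item\label{m:red} $\G$ is locally reducible.
\item\label{m:std} Some conjugate of $\G$ in $G_0$ is commensurable to $\G_0$.
\end{enumerate}
\end{maintheorem}

\noindent The implication \eqref{m:std}$\Rightarrow$\eqref{m:G} is the Density Theorem. We prove that it accounts for every type-preserving uniform lattice whose commensurator is dense anywhere.

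The closest earlier results obtain commensurability from separability. Haglund~\cite{H1} introduced the holonomy of a type-preserving lattice along walls, and used separability of subgroups to remove it. Shepherd~\cite{S} showed that a uniform lattice in $G$ is commensurable to a conjugate of $\G_0$ if and only if all of its convex subgroups are separable. With Agol's theorem~\cite{A}, this shows that every uniform lattice has dense commensurator when $X$ is Gromov hyperbolic. Without hyperbolicity there can be lattices of other kinds, including irreducible arithmetic lattices and the simple lattices of Burger--Mozes~\cite{BM} in products of trees. To our knowledge, the lattices with dense commensurator had not been determined in this setting.

The nerve of the Coxeter system of $X$ is \emph{rigid} if no nontrivial automorphism of it fixes the star of a vertex. This holds, for instance, for products of any number of regular trees. For such buildings we can treat all uniform lattices in $G$.

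\begin{corollary}\label{c:rigid}
If the nerve is rigid, then a uniform lattice in $G$ has dense commensurator if and only if one of its conjugates is commensurable to $\G_0$.
\end{corollary}

\noindent One case is not settled here. If the nerve is not rigid and $X$ is not hyperbolic, our theorem says nothing about a lattice in $G$ none of whose finite index subgroups is conjugate into $G_0$.

The proof of the Commensurator Theorem has two parts. In Section~\ref{s:reducible} we prove \eqref{m:open}$\Rightarrow$\eqref{m:red}. If the stabilizer of a product has nondiscrete image on an irreducible factor, then the commensurator forces the closure of this image to be large. Signs of permutations then show that its chamber stabilizers are not topologically finitely generated, which is impossible. The use of topological finite generation to constrain projections of lattices goes back to Burger--Mozes--Zimmer~\cite{BMZ}; see also Caprace's appendix to~\cite{R}.

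In Section~\ref{s:fillings} we prove \eqref{m:red}$\Rightarrow$\eqref{m:std} by constructing a finite index subgroup of $\G$ without holonomy. We cannot apply Dehn filling to $\G$ directly, since $\G$ need not be hyperbolic. Instead we introduce the types one at a time. Each new type gives a splitting, and hence virtually free quotients of the stabilizers of certain residues. We make these quotients finite by repeated use of Wise's Malnormal Special Quotient Theorem~\cite{W}. Iterating that theorem along a family of intersections is an idea of Wise and of Huang--Wise~\cite{HW}, who treat graphs of hyperbolic groups. What allows us to pass from one splitting to the next is a lifting property for chains of residues, which survives both operations.

Kubena and Thomas~\cite{KT} raise the problem of whether commensurators of uniform lattices are always either discrete or dense. By the Commensurator Theorem, the commensurator of a type-preserving uniform lattice is either nowhere dense or dense. In Section~\ref{s:applications} we show that ``nowhere dense'' cannot be improved to ``discrete'', even for irreducible buildings.

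\begin{theorem}\label{t:neither}
There is a thick irreducible regular right-angled building with a uniform lattice $\G\le G_0$ whose commensurator is neither discrete nor dense in $G$.
\end{theorem}

\section{Background}\label{s:background}

We fix notation for buildings in Section~\ref{ss:buildings} and recall their residues in Section~\ref{ss:residues}. Section~\ref{ss:holonomy} contains Haglund's holonomy criterion, and Section~\ref{ss:dehn} states the results on Dehn filling that we use.

\subsection{Right-angled buildings and their lattices}\label{ss:buildings}

Let $(W,S)$ be a right-angled Coxeter system with $S$ finite, and let $q_s\ge2$ be an integer for each $s\in S$. Put $G_s=\Z/q_s\Z$. The group $\G_0$ is the graph product of the $G_s$, in which $G_s$ commutes with $G_t$ when $m_{st}=2$. The chambers of $X$ are the elements of $\G_0$, and $x,y$ are $s$--adjacent when $x^{-1}y\in G_s-\{1\}$. The group $\G_0$ acts by left multiplication.

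We regard $X$ and its residues as sets of chambers with the gallery metric. The group $G$ consists of the automorphisms of the Davis realization which permute the chambers. Equivalently, it is the automorphism group of the adjacency graph of chambers. It carries the topology of pointwise convergence. A subgroup is a uniform lattice exactly when it has finite chamber stabilizers and finitely many orbits of chambers.

A subset of $S$ is \emph{irreducible} if it is connected under the relation $m_{st}=\infty$. For $J\subset S$ we put
\[ J^\perp=\{t\in S-J \mid m_{st}=2 \text{ for all } s\in J\}. \]

\subsection{Residues, walls and trees}\label{ss:residues}

The following facts can be found in \cite[Sections 2--4]{C}; the extension property is due to Haglund--Paulin~\cite{HP}.

\begin{itemize}
\item[(R1)] Each residue $R$ is convex and has a nearest point projection $\pi_R\colon X\to R$. If $R'$ is a residue, then $\pi_R(R')$ is a residue, which equals $R\cap R'$ when this is nonempty. The residues $R,R'$ are \emph{parallel} if each projects onto the other. The residues $\pi_R(R')$ and $\pi_{R'}(R)$ are always parallel.
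\item[(R2)] A residue $R$ of type $J$ lies in a unique residue $\widehat R$ of type $J\cup J^\perp$. This is a product $R\times R^\perp$, where $R^\perp$ has type $J^\perp$. The residues parallel to $R$ are the $J$--residues in $\widehat R$.
\item[(R3)] Every type-preserving automorphism of a residue extends to an element of $G_0$. A permutation $\alpha$ of a panel $\sigma$ has such an extension which fixes each chamber $x$ for which $\alpha$ fixes $\pi_\sigma(x)$.
\end{itemize}

We write $R'\preceq R$ if $R'$ is parallel to a residue contained in $R$. By (R2) this relation is transitive, and by (R1) we have $\pi_R(R')\preceq R'$.

An \emph{$s$--wall} is a residue of type $\{s\}\cup s^\perp$. Its $q_s$ residues of type $s^\perp$ are its \emph{branches}. Let $T_s(X)$ be the graph whose vertices are the $s$--walls and the residues of type $S-\{s\}$, and whose edges are the residues of type $s^\perp$, with incidence given by inclusion. This is the Bass--Serre tree of the usual amalgam decomposition of $\G_0$. Each chamber lies in exactly one edge, so a gallery determines a path in $T_s(X)$. Removing a wall $M$ from the tree divides the chambers into $q_s$ \emph{wings}. These are the fibers of $\pi_\sigma$, for any $s$--panel $\sigma\subset M$.

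Let $\G\le G_0$ be a uniform lattice. The stabilizer $\G_R$ of a residue $R$ acts properly and cocompactly on $R$, and so is finitely generated. Define
\[ \Lambda_R=\bigcap_{R'\text{ parallel to }R}\G_{R'}. \]
This is the kernel of the action of $\G_{\widehat R}$ on the factor $R^\perp$. Thus \emph{$\G$ is locally reducible if and only if $\Lambda_R$ has finite index in $\G_R$ for every residue $R$}. If $R'\preceq R$, then $\Lambda_{R'}\le\Lambda_R$, since every residue parallel to $R$ contains a residue parallel to $R'$.

\subsection{Holonomy}\label{ss:holonomy}

A subgroup $K\le G_0$ has \emph{trivial holonomy} if each element of $K$ which stabilizes a wall stabilizes all of its branches. The next lemma is essentially due to Haglund~\cite{H1,H2}. We include a proof.

\begin{lemma}\label{l:holonomy}
\begin{enumerate}
\item A subgroup $K\le G_0$ with trivial holonomy is conjugate in $G_0$ to a subgroup of $\G_0$.
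\item $\Comm_{G_0}(\G_0)$ is dense in $G_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{coloring} $\mu$ assigns to each $s$--wall, for each $s\in S$, a bijection from its branches to $G_s$. Given $\mu$, let $a\in G_s$ move each chamber within its $s$--panel so as to add $a$ to the color of its branch. By (R2) these moves commute for commuting types, so they define a right action of $\G_0$ on $X$. A reduced word in $\G_0$ traces out a gallery of reduced type. Hence the action is free, as well as transitive. For each chamber $x$, the orbit map $g_{\mu,x}(\gamma)=x\cdot\gamma$ is therefore an element of $G_0$. A subgroup of $G_0$ preserving $\mu$ commutes with the right action, and so lies in $g_{\mu,x}\G_0g_{\mu,x}^{-1}$. A group with trivial holonomy preserves a coloring, since we may color one wall in each orbit arbitrarily. This proves (1).

For (2), let $\mu_0$ be the coloring given by the retractions $\G_0\to G_s$. It is preserved by the kernel $\G_1$ of $\G_0\to\prod_sG_s$, and every $g\in G_0$ equals $g_{g\mu_0,g(1)}$. Fix $g$ and a ball $B$ about the chamber $1$. Wall stabilizers are separable in $\G_0$, being conjugates of retracts of a residually finite group. So there is a finite index subgroup $\G_2\le\G_1$ such that distinct walls meeting $gB$ lie in distinct $\G_2$--orbits. Choose a $\G_2$--invariant coloring $\mu$ which agrees with $g\mu_0$ on these walls. Then $h=g_{\mu,g(1)}$ agrees with $g$ on $B$. The uniform lattices $\G_0$ and $h\G_0h^{-1}$ both contain the uniform lattice $\G_2$, so $h$ commensurates $\G_0$.
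\end{proof}

\subsection{Dehn filling}\label{ss:dehn}

Let $H$ be a hyperbolic group which is virtually compact special, and hence residually finite. Let $\cP$ be a finite almost malnormal collection of infinite quasiconvex subgroups. For us a \emph{filling} is a choice of finite index normal subgroups $N_P\le P$, for $P\in\cP$. The conjugates of the $N_P$ are the \emph{filling subgroups}, and $N$ is the subgroup which they generate. A statement holds for \emph{deep} fillings if it holds whenever each $N_P$ lies in a suitable finite index subgroup of $P$. By residual finiteness, deep fillings avoid any given finite set of nontrivial elements.

\begin{theorem}[Wise, {\cite[Theorem 12.2]{W}}]\label{t:msqt}
For deep fillings, $H/N$ is hyperbolic and virtually compact special.
\end{theorem}

Let $\cQ$ be a finite set of quasiconvex subgroups of $H$ which are \emph{full}, meaning that each infinite intersection $Q\cap hPh^{-1}$ has finite index in $hPh^{-1}$. Only finitely many double cosets $QhP$ give infinite intersections. So for deep fillings, $Q$ contains $hN_Ph^{-1}$ whenever $Q\cap hPh^{-1}$ is infinite.

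Let $Y$ be the cusped space of $(H,\cP)$, obtained from a Cayley graph by attaching a combinatorial horoball to each left coset of each $P\in\cP$; see~\cite{GM1}. It is a locally finite graph. The \emph{depth} of a point is its distance from the Cayley graph. Each horoball has a corresponding filling subgroup. For deep fillings, $N\bs Y$ is the cusped space of $H/N$ relative to the finite groups $P/N_P$, apart from redundant edges. There are constants $\delta$ and $\lambda$, independent of the filling, such that the following hold.

\begin{itemize}
\item[(F1)] For deep fillings, $Y$ and $N\bs Y$ are $\delta$--hyperbolic.
\item[(F2)] Let $Q\in\cQ$. Each point $y$ of a geodesic in $Y$ with endpoints in $Q$ is within $\depth(y)+\lambda$ of $Q$. For deep fillings, the same holds in $N\bs Y$ for the image of $Q$.
\item[(F3)] Given $D>0$, the following holds for deep fillings. If $z\in H$ and $1\ne n\in N$, then a geodesic in $Y$ from $z$ to $nz$ reaches depth at least $D$ in some horoball whose filling subgroup contains an element $m$ with $d_Y(z,mnz)<d_Y(z,nz)$.
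\end{itemize}

\noindent Statements (F1) and (F2) express uniform hyperbolicity and uniform relative quasiconvexity. They are \cite[Propositions 2.3 and 4.3]{AGM}; for groups with torsion see the appendix to~\cite{A}, and~\cite{GM2}. Statement (F3) is the Greendlinger Lemma of \cite[Lemma 2.26]{GMS} and \cite[Section 6]{GM3}.

\section{Reducibility of lattices with dense commensurator}\label{s:reducible}

In this section we prove that \eqref{m:open} implies \eqref{m:red}. For a locally compact group $F$, let $\Res(F)$ be the intersection of its open normal subgroups. This closed subgroup does not change when $F$ is replaced by an open subgroup of finite index. By Caprace--Monod \cite[Corollary 4.1]{CM}, a compactly generated totally disconnected locally compact group with $\Res(F)=1$ has a compact open normal subgroup.

\begin{lemma}\label{l:signs}
Let $D$ be a locally finite regular right-angled building, of irreducible type and of rank at least two. Let $F\le\Aut_0(D)$ be a closed subgroup with finitely many orbits of chambers. Suppose that the chamber stabilizers of $F$ are topologically finitely generated, and that the normalizer of $\Res(F)$ in $\Aut_0(D)$ is open. Then $F$ is discrete.
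\end{lemma}

\begin{proof}
Suppose not. If all parameters were $2$, then $\Aut_0(D)$ would act freely on chambers. So $q_t\ge3$ for some type $t$. Put $T=T_t(D)$. Since some type fails to commute with $t$, this tree has no leaves.

We first check that $\Aut_0(D)$ acts faithfully on $T$. By irreducibility there is a word $(u_1,\dots,u_l)$ with $u_1=u_l=t$ in which every type occurs and consecutive letters do not commute. Let $x$ be any chamber, let $y$ be the end of a gallery of this type from $x$, and let $e_x,e_y$ be the edges of $T$ containing them. The word is the only reduced expression for its element of $W$, and neither begins nor ends in $t^\perp$. So $x$ and $y$ realize the distance between $e_x$ and $e_y$. If $\pi_{e_x}(e_y)$ contained the $s$--panel of $x$, then $x$ and $y$ would lie in one $s$--wall. Then $s$ would commute with every type, which is false. Hence $\pi_{e_x}(e_y)=\{x\}$, and an automorphism acting trivially on $T$ fixes $x$.

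A compact normal subgroup of $F$ fixes a nonempty $F$--invariant subtree of $T$. As $F$ acts cocompactly and $T$ has no leaves, this subtree is $T$, so the subgroup is trivial. Since $F$ is compactly generated and nondiscrete, it follows that there is an element $n\ne1$ of $\Res(F)$.

Next we find a wing $V$ of a $t$--wall with $nV\cap V=\emptyset$. The element $n$ moves some branch of some $t$--wall $M$. If $nM=M$, let $V$ be the wing containing that branch. Otherwise, use $q_t\ge3$ to choose a wing $V$ of $M$ containing neither $nM$ nor $n^{-1}M$. Then $nV$ is a wing of $nM$ not containing $M$, so it is disjoint from $V$.

Fix a chamber $c\in V\cap M$. Its stabilizer $F_c$ preserves $V$. For $h\in F_c$, let $\chi_i(h)$ be the sign of the permutation induced by $h$ on the chambers of $V$ at distance $i$ from $c$. The homomorphism
\[ \chi=(\chi_i)_{i\ge1}\colon F_c\longrightarrow\prod_{i\ge1}\{\pm1\} \]
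is continuous. As $F_c$ is topologically finitely generated, $\chi$ has finite image, and so has open kernel.

Choose a type $u$ not commuting with $t$. Let $c_k$ be the end of a gallery from $c$ of type $(u,t,u,\dots,t,u)$ and length $2k+1$. Let $M_k$ be the $t$--wall containing $c_k$, and let $y,y'$ be two further chambers in the $t$--panel of $c_k$. By (R3) there is $a_k\in\Aut_0(D)$ which exchanges $y$ and $y'$ and is supported in their two wings. The gallery determines a geodesic in $T$ leading away from $M$, so these wings lie in $V$. Also $\pi_{M_k}(c)=c_k$. A gallery from $c$ into either wing must reach $M_k$ and then change branch. Hence $y$ and $y'$ are the only chambers of these wings within distance $2k+2$ of $c$.

It follows that $a_k\to1$. So for large $k$ the element $a_k$ normalizes $\Res(F)$, and
\[ h_k=a_k\,(na_k^{-1}n^{-1})\in\Res(F)\le F. \]
The second factor is supported in $nV$, so $h_k$ agrees with $a_k$ on $V$. Thus $h_k\in F_c$ and $\chi_{2k+2}(h_k)=-1$. Since $h_k\to1$, this contradicts openness of the kernel of $\chi$.
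\end{proof}

\begin{proposition}\label{p:reducible}
Let $\G\le G_0$ be a uniform lattice. If the closure of $\Comm_G(\G)$ contains a nonempty open subset of $G_0$, then $\G$ is locally reducible.
\end{proposition}

\begin{proof}
Put $C=\Comm_G(\G)$. The subgroup $\overline C\cap G_0$ of $G_0$ is open and contains $\G$, so it has finite index.

Let $R$ be a residue of type $J$ and let $c\in R$. We must show that $\G_R$ acts on $R^\perp$ through a finite group. It suffices to do this for each irreducible factor of $R^\perp$ of rank at least two. Let $I\subset J^\perp$ be the type of such a factor and put $I'=I^\perp$. Since $I'$ contains $J$ and $J^\perp-I$, we have $(I')^\perp=I$. Let $D$ and $D'$ be the residues of types $I$ and $I'$ containing $c$, and let $\Pi=\widehat D=D\times D'$. Then $\G_R\le\G_{D'}$, so it is enough to show that $\G_{D'}$ acts on the factor $D$ through a finite group.

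Let $E$ be the group of elements of $G$ which stabilize $\Pi$, permute its $I$--residues, and permute its $I'$--residues. The action on the factor $D$ gives a continuous homomorphism $p\colon E\to\Aut(D)$. By (R3), $p(E\cap G_0)=\Aut_0(D)$.

We claim that $E$ is open in $G$. Let $g\in G$ fix $c$ and all adjacent chambers. The $s^\perp$--residue of $c$ can be described without reference to types. Indeed, fix a chamber $c'$ which is $s$--adjacent to $c$. The residue consists of the initial vertices of the oriented edges obtained from $(c,c')$ by repeatedly passing to the opposite side of an induced $4$--cycle in the adjacency graph. So $g$ preserves this residue for every $s$. As $I=(I')^\perp$ and $I'=I^\perp$, both $D$ and $D'$ are intersections of such residues. Hence $g$ preserves $D$, $D'$ and the convex hull $\Pi$ of their union, and commutes with $\pi_D$ and $\pi_{D'}$. Thus $g\in E$, proving the claim.

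Let $F$ be the closure of $p(\G_\Pi)$ in $\Aut_0(D)$. It has finitely many orbits of chambers. The stabilizer $F_c$ is the closure of $p(\G_{D'})$, so it is topologically finitely generated. The same argument applies at every chamber of $D$.

Each $g\in C\cap E$ commensurates $\G\cap E=\G_\Pi$. Therefore $F$ and $p(g)Fp(g)^{-1}$ share an open subgroup of finite index, and $p(g)$ normalizes $\Res(F)$. Since $E$ is open, $C\cap E$ is dense in $\overline C\cap E$, so $p(\overline C\cap E)$ also normalizes $\Res(F)$. The normalizer of $\Res(F)$ in $\Aut_0(D)$ is thus a closed subgroup of finite index, and hence open. By Lemma~\ref{l:signs} above, $F$ is discrete. So $F_c$ is finite, as required.
\end{proof}

\section{Fillings}\label{s:fillings}

The goal of this section is the following result.

\begin{theorem}\label{t:holonomy}
A locally reducible uniform lattice $\G\le G_0$ has a finite index subgroup with trivial holonomy.
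\end{theorem}

In Section~\ref{ss:lifting} we derive some lifting properties of Dehn fillings. Section~\ref{ss:systems} sets up the induction. Its two steps are carried out in Sections~\ref{ss:tree} and~\ref{ss:fill}.

\subsection{Lifting through a Dehn filling}\label{ss:lifting}

We use the notation of Section~\ref{ss:dehn} above. By a \emph{coset} we mean a left coset $Z$ of a member of $\cQ$. Let $N(Z)$ be the group generated by the filling subgroups contained in $\Stab_H(Z)$. The next proposition is close to results in \cite[Section 6]{GM3} and \cite[Lemma 12.10]{W}. We prove the form that we need.

\begin{proposition}\label{p:lifting}
Fix $r\ge1$ and $L\ge0$. The following hold for deep fillings.
\begin{enumerate}
\item\label{f:qc} The image of each $Q\in\cQ$ is quasiconvex in $H/N$.
\item\label{f:chain} Let $z_0,\dots,z_r\in H$ and let $Z_1,\dots,Z_r$ be cosets, with $z_{i-1}$ and $z_i$ within word distance $L$ of $Z_i$. If $z_r=nz_0$ with $n\in N$, then $n\in N(Z_r)\cdots N(Z_1)$.
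\item\label{f:int} Let $Z,Z'$ be cosets. Any element of infinite order in $H/N$ lying in the images of both $\Stab(Z)$ and $\Stab(Z')$ is the image of an element of $\Stab(Z)\cap\Stab(nZ')$, for some $n\in N$.
\end{enumerate}
\end{proposition}

\begin{proof}
The groups $P/N_P$ are finite. So a geodesic of $N\bs Y$ with endpoints in $H/N$ spends bounded time in each horoball, with a bound depending on the filling. Together with (F2), this gives \eqref{f:qc}.

We prove \eqref{f:chain} by induction on $d_Y(z_0,nz_0)$, the case $n=1$ being trivial. Join $z_0$ to $z_r$ by a path made of $2r$ geodesics of length at most $L$ and, for each $i$, a geodesic with endpoints in $Z_i$. Take a horoball $B$ and an element $m$ as in (F3), with $D>L+3r\delta$ to be specified. By thinness of polygons, our path reaches depth $D-3r\delta$ in $B$. It does so on the geodesic belonging to some $Z_i$. The points where this geodesic enters and leaves $B$ are within $\lambda$ of $Z_i$ by (F2), and are at least $2(D-3r\delta)$ apart.

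If $\Stab(Z_i)\cap\Stab(B)$ is finite, then only finitely many depth zero vertices of $B$ are within $\lambda$ of $Z_i$. There are finitely many $H$--orbits of pairs $(Z,B)$ at distance at most $\lambda$, so the diameter of this finite set has a bound independent of $Z_i$, $B$ and the filling. Choose $D$ so that $2(D-3r\delta)$ exceeds this bound. Then the intersection is infinite, and hence $m\in N(Z_i)$.

Now replace $z_l$ by $mz_l$ for $l\ge i$, and $Z_l$ by $mZ_l$ for $l>i$. The hypotheses hold with $mn$ in place of $n$. By induction,
\[ mn\in mN(Z_r)\cdots N(Z_{i+1})m^{-1}\,N(Z_i)\cdots N(Z_1), \]
and \eqref{f:chain} follows.

For \eqref{f:int}, let $h$ be the given element, and choose points $y,y'$ in the images of $Z,Z'$. For large $l$, a long middle segment of a geodesic $[y,h^ly]$ in $N\bs Y$ lies within $2\delta$ of $[y',h^ly']$. By the first paragraph, this segment contains a vertex of depth zero. So by (F2), the images of $Z$ and $Z'$ are at distance at most $4\delta+2\lambda$. After replacing $Z'$ by an $N$--translate, there are therefore $z\in Z$ and $z'\in Z'$ at word distance at most $L'$, where $L'$ is independent of the filling.

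Choose $a\in\Stab(Z)$ and $b\in\Stab(Z')$ mapping to $h$, and put $k=ab^{-1}\in N$. Then $az'=kbz'$ lies in $kZ'$. So \eqref{f:chain}, with constants $2$ and $L'$, applies to the points $z,az,kz$ and the cosets $Z,kZ'$. It gives $k=(kb_1k^{-1})a_1$ with $a_1\in N(Z)$ and $b_1\in N(Z')$. Thus $k=a_1b_1$. The element $a_1^{-1}a=b_1b$ stabilizes both cosets and maps to $h$.
\end{proof}

\subsection{Systems of kernels}\label{ss:systems}

From now on $\G\le G_0$ is a locally reducible uniform lattice. Write $S=\{s_1,\dots,s_\nu\}$ and $S_j=\{s_1,\dots,s_j\}$. Call a subset of $S$ \emph{essential} if it is irreducible and has at least two elements. Order the essential sets first by the largest index occurring in them and then by cardinality, breaking ties arbitrarily. Each essential set comes after all of its essential proper subsets.

\begin{definition}
Let $\cD$ be an initial segment of the essential sets. A \emph{system of kernels} on $\cD$ assigns to each residue $P$ with type in $\cD$ a finite index subgroup $N_P\le\Lambda_P$, such that parallel residues receive the same subgroup and $N_{\gamma P}=\gamma N_P\gamma^{-1}$ for all $\gamma\in\G$. For any residue $R$ we then put
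\[ K_R=\langle N_P\mid P\preceq R,\ \text{the type of $P$ is in }\cD\rangle. \]
\end{definition}

We will use the following properties.
\begin{itemize}
\item[(K1)] We have $K_R\le\Lambda_R$ and $K_{\gamma R}=\gamma K_R\gamma^{-1}$. If $R'\preceq R$, then $K_{R'}\le K_R$.
\item[(K2)] If every essential subset of the type of $R$ is in $\cD$, then $K_R$ acts cocompactly on $R$, and so has finite index in $\G_R$.
\item[(K3)] If $M$ has type $\{s\}\cup I$ with $I\subset s^\perp$, then $K_M=K_e$ for each $I$--residue $e\subset M$.
\end{itemize}
Property (K1) is immediate. For (K2), write $R$ as a product of irreducible residues. The factors of rank one are finite. For any other factor $P$, local reducibility shows that $N_P$ acts cocompactly on $P$, and it acts trivially on the remaining factors. For (K3), every essential subset of $\{s\}\cup I$ lies in $I$, and the $I$--residues in $M$ are parallel.

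A \emph{chain} of length $r$ from $x$ to $y$ is a sequence of residues $(R_1,\dots,R_r)$, together with chambers $x=x_0,x_1,\dots,x_r=y$ such that $x_{i-1},x_i\in R_i$.

\begin{lemma}\label{l:rotate}
Let $(R_1,\dots,R_r)$ be a chain from $x$ to $y$, and let $n_i\in K_{R_i}$. Put $m_0=1$, $m_i=n_i\cdots n_1$ and $R_i^*=m_{i-1}^{-1}R_i$. Then $(R_1^*,\dots,R_r^*)$ is a chain from $x$ to $m_r^{-1}y$, and
\[ m_rK_{R_r^*}\cdots K_{R_1^*}=K_{R_r}\cdots K_{R_1}. \]
\end{lemma}

\begin{proof}
The chambers of the new chain are the $m_i^{-1}x_i$. Since $K_{R_i^*}=m_{i-1}^{-1}K_{R_i}m_{i-1}$, the left side telescopes to $n_rK_{R_r}\cdots n_1K_{R_1}$.
\end{proof}

We can now state the inductive hypothesis.

\begin{definition}\label{d:good}
A system of kernels is \emph{good at level $j$} if the following hold for every residue $A$ of type $S_j$. Here $H=\G_A/K_A$, and for a residue $R\subset A$ we write $H_R$ for the image of $\G_R$ in $H$.
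\begin{itemize}
\item[(a)] The group $H$ is hyperbolic and virtually compact special, and each $H_R$ is quasiconvex.
\item[(b)] If $k\in K_A$ and $(R_1,\dots,R_r)$ is a chain in $A$ from $x$ to $kx$, with $r\le\nu-j+4$, then $k\in K_{R_r}\cdots K_{R_1}$.
\item[(c)] If $h\in H_R\cap H_{R'}$ has infinite order, then a nontrivial power of $h$ lies in $H_{\pi_R(kR')}$ for some $k\in K_A$.
\end{itemize}
\end{definition}

\noindent Condition (b), applied to chains of length one, gives $K_A\cap\G_R=K_R$ for each $R\subset A$. The empty system is good at level $0$, since there $A$ is a chamber, $K_A$ is trivial and $H$ is finite.

\subsection{Adding a type}\label{ss:tree}

\begin{proposition}\label{p:tree}
Let $\cD$ consist of all essential subsets of $S_{j-1}$. A system of kernels on $\cD$ which is good at level $j-1$ is good at level $j$.
\end{proposition}

\begin{proof}
Let $A$ have type $S_j$ and let $T=T_{s_j}(A)$. The vertices of $T$ are the $s_j$--walls of $A$ and the residues of type $S_{j-1}$ in $A$. We call the latter \emph{regions}.

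Let $e$ be an edge, joining a region $v$ to a wall $M$. By (b) at level $j-1$ we have $K_v\cap\G_e=K_e$, and by (K3) we have $K_M=K_e$. So the normal subgroups $K_v$ and $K_M$ of the vertex groups agree on edge groups. They generate $K_A$, and they have finite index in the vertex groups by (K2). Hence $H$ is the fundamental group of a finite graph of finite groups, with Bass--Serre tree $K_A\bs T$. In particular, $K_A\cap\G_w=K_w$ for each vertex $w$ of $T$. The group $H$ is finitely generated and virtually free, and each $H_R$ is finitely generated. This proves (a).

We prove (b) by induction on $d_T(v_0,kv_0)$, where $v_0$ is the region containing $x$. If $kv_0=v_0$, then $k\in K_{v_0}$. Project the chain to $v_0$ and apply (b) at level $j-1$. The conclusion follows because $K_{\pi_{v_0}(R_i)}\le K_{R_i}$, by (K1).

Otherwise, the geodesic from $v_0$ to $kv_0$ maps to a closed path in the tree $K_A\bs T$, and this path must backtrack. So the geodesic has consecutive edges $e,e'$, meeting at a vertex $v$, with $e'=ne$ for some $n\in K_A\cap\G_v=K_v$. By (K3), $v$ is not a wall, so it is a region. A minimal gallery from $x$ to $v$ enters $v$ through $e$, so $\pi_v(x)\in e$. Likewise $\pi_v(kx)\in e'$. Therefore
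\[ (\pi_v(R_1),\dots,\pi_v(R_r),e') \]
is a chain in $v$ from $\pi_v(x)$ to $n\pi_v(x)$. Its length is $r+1$, so (b) at level $j-1$ applies. We obtain $n=n'n_r\cdots n_1$ with $n'\in K_{e'}$ and $n_i\in K_{R_i}$.

The element $m=n_r\cdots n_1$ fixes $v$ and takes $e$ to $e'$. Hence the geodesics from $v$ to $mv_0$ and to $kv_0$ share their first edge, and
\[ d_T(v_0,m^{-1}kv_0)=d_T(mv_0,kv_0)<d_T(v_0,kv_0). \]
Lemma~\ref{l:rotate} gives a chain $(R_i^*)$ in $A$ from $x$ to $m^{-1}kx$. By induction $m^{-1}k\in K_{R_r^*}\cdots K_{R_1^*}$, and the same lemma then gives (b).

For (c), note that $h$ acts hyperbolically on $K_A\bs T$. The edges of $T$ meeting $R$ form a $\G_R$--invariant subtree, whose image contains the axis of $h$. The same holds for $R'$. After replacing $R'$ by a $K_A$--translate, we may thus choose an edge $e$ of $T$ and chambers $x\in R\cap e$ and $x'\in R'\cap e$.

Fix $l\ge1$. Choose $g\in\G_R$ and $g'\in\G_{R'}$ mapping to $h^l$, and put $k=g(g')^{-1}\in K_A$. The chambers $x',x,gx,gx',kx'$ make $(e,R,ge,kR')$ a chain from $x'$ to $kx'$. By (b),
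\[ k=(ka'k^{-1})(gbg^{-1})\,a\,b' \qquad\text{with } a'\in K_{R'},\ a\in K_R,\ b,b'\in K_e. \]
Put $g_1=a^{-1}g\in\G_R$ and $g_1'=a'g'\in\G_{R'}$. The equation becomes $g_1=b'g_1'b$, so $g_1e=b'g_1'e$. Thus both $R$ and $b'R'$ meet both $e$ and $g_1e$. By (R1), the residue $R_l=\pi_R(b'R')$ also meets $e$ and $g_1e$.

Since $K_e$ acts cocompactly on $e$, only finitely many $K_A$--orbits of residues contain a residue meeting $e$. The group $H$ permutes the $K_A$--orbits of residues. As $g_1$ maps to $h^l$, both $[R_l]$ and $h^{-l}[R_l]$ belong to this finite set. So the pair $([R_l],h^{-l}[R_l])$ is the same for two different values $l,l'$. Then $h^{l-l'}$ fixes $[R_l]$, which means that it lies in $H_{R_l}$.
\end{proof}

\subsection{Filling the residues of one type}\label{ss:fill}

\begin{proposition}\label{p:fill}
Suppose that the first essential set $J$ not in $\cD$ has largest index $j$. A system of kernels on $\cD$ which is good at level $j$ extends to a system on $\cD\cup\{J\}$ which is good at level $j$.
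\end{proposition}

\begin{proof}
Let $A$ have type $S_j$, and use the notation of Definition~\ref{d:good} for the given system. For a $J$--residue $P\subset A$, put $P^+=\widehat P\cap A$. This is a product $P\times P'$, where $P'$ has type $J^\perp\cap S_j\subset S_{j-1}$. By (K2), the subgroup $K_{P'}\le K_A$ acts cocompactly on $P'$. Hence $H_P$ has finite index in $H_{P^+}$. By local reducibility, so does the image of $\Lambda_P$.

We claim that for every residue $R\subset A$,
\begin{equation}\label{e:full}
H_{P^+}\cap H_R\text{ is infinite}\quad\Longrightarrow\quad P\preceq kR\text{ for some }k\in K_A.
\end{equation}
Indeed, an infinite subgroup of a hyperbolic group contains an element of infinite order. So by (c), the group $H_{\pi_P(kR)}$ is infinite for some $k\in K_A$. By (K2), each residue properly contained in $P$ has stabilizer with finite image in $H$. Hence $\pi_P(kR)=P$, which proves \eqref{e:full}.

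Let $\cP$ consist of the infinite groups $H_{P^+}$, with $P^+$ running over representatives of the $\G_A$--orbits of such residues. If $H_{P^+}\cap H_{P_1^+}$ is infinite, then \eqref{e:full} with $R=P_1$ shows that $P^+=kP_1^+$ for some $k\in K_A$. So $\cP$ is almost malnormal. Let $\cQ$ consist of the groups $H_R$, with $R$ running over representatives of the $\G_A$--orbits of residues in $A$. These groups are full, since the conclusion of \eqref{e:full} implies that $H_R$ contains the image of $\Lambda_P$. All members of $\cP$ and $\cQ$ are quasiconvex by (a).

We now define the new kernels. Fix a large integer $\ell$. For each $J$--residue $P$ of $X$, let $N_P$ be the intersection of all subgroups of $\Lambda_P$ which contain $K_P$ and have index at most $\ell$. This has finite index, as $\Lambda_P$ is finitely generated. It is equivariant and depends only on the parallel class of $P$. So we obtain a system on $\cD\cup\{J\}$, whose groups we denote by $K'_R$.

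For $P\subset A$, the image of $N_P$ is normal of finite index in $H_{P^+}$. Any given finite index subgroup of $H_{P^+}$ contains this image once $\ell$ is large, because its preimage in $\Lambda_P$ contains $K_P$. In particular the image is trivial for large $\ell$ if $H_{P^+}$ is finite. So the images define a filling of $(H,\cP)$, as deep as we wish, with kernel $N=K'_A/K_A$. There are finitely many $\G$--orbits of residues, so one value of $\ell$ serves for all $A$.

Condition (a) for the new system follows from Theorem~\ref{t:msqt} and Proposition~\ref{p:lifting}\eqref{f:qc}. For (c), Proposition~\ref{p:lifting}\eqref{f:int} lifts the given element to $H_R\cap H_{k'R'}$ for some $k'\in K'_A$. The lift has infinite order, and we apply (c) for the old system.

For (b), let $k\in K'_A$ and let $(R_1,\dots,R_r)$ be a chain in $A$ from $x$ to $kx$, with chambers $x_i$. Fix a base chamber $x_*\in A$. Choose $\gamma_i\in\G_A$ with $\gamma_ix_*$ uniformly close to $x_i$ and with $\gamma_r=k\gamma_0$. Write $R_i=\eta_iR_i^0$, where $\eta_i\in\G_A$ and $R_i^0$ is one of our representatives. Let $Z_i$ be the image of $\eta_i\G_{R_i^0}$ in $H$, so that $\Stab(Z_i)=H_{R_i}$. Stabilizers of residues act cocompactly on them. So the images of $\gamma_{i-1}$ and $\gamma_i$ are within a constant $L$ of $Z_i$, with $L$ independent of the chain and of $\ell$. By Proposition~\ref{p:lifting}\eqref{f:chain}, the image of $k$ lies in $N(Z_r)\cdots N(Z_1)$.

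A filling subgroup contained in $H_{R_i}$ is infinite, and is the image of some $N_P$. By \eqref{e:full}, after translating $P$ by an element of $K_A$ we have $P\preceq R_i$. This does not change the image of $N_P$. Hence $N(Z_i)$ lies in the image of $K'_{R_i}$. We may therefore choose $n_i\in K'_{R_i}$ such that $m=n_r\cdots n_1$ satisfies $m^{-1}k\in K_A$. Apply Lemma~\ref{l:rotate} to the new system, obtaining a chain $(R_i^*)$ in $A$ from $x$ to $m^{-1}kx$. Condition (b) for the old system gives
\[ k\in mK_{R_r^*}\cdots K_{R_1^*}\subset mK'_{R_r^*}\cdots K'_{R_1^*}=K'_{R_r}\cdots K'_{R_1}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:holonomy}]
Start with the empty system at level $0$. For $j=1,\dots,\nu$, apply Proposition~\ref{p:tree} once, and then apply Proposition~\ref{p:fill} to each essential set of largest index $j$ in turn. The result is a system on all essential sets which is good at level $\nu$. By (K2), the group $K_X$ has finite index in $\G$. Let $M$ be a wall and $e$ any of its branches. By (b) and (K3),
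\[ K_X\cap\G_M=K_M=K_e\le\G_e. \]
So $K_X$ has trivial holonomy.
\end{proof}

\section{Proof of the Commensurator Theorem}\label{s:proof}

Commensurable subgroups have the same commensurator, and conjugate subgroups have conjugate commensurators. So \eqref{m:std} implies \eqref{m:G} by the Density Theorem~\cite{KT,H2}, and \eqref{m:std} implies \eqref{m:G0} by Lemma~\ref{l:holonomy}(2). Each of \eqref{m:G} and \eqref{m:G0} clearly implies \eqref{m:open}. Proposition~\ref{p:reducible} shows that \eqref{m:open} implies \eqref{m:red}.

Finally, assume \eqref{m:red}. By Theorem~\ref{t:holonomy}, some finite index subgroup $K\le\G$ has trivial holonomy. By Lemma~\ref{l:holonomy}(1), there is $g\in G_0$ with $gKg^{-1}\le\G_0$. This subgroup has finitely many orbits of chambers, so it has finite index in $\G_0$. Thus $g\G g^{-1}$ is commensurable to $\G_0$, which is \eqref{m:std}. \qed

\section{Further applications}\label{s:applications}

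We now prove Corollary~\ref{c:rigid} and Theorem~\ref{t:neither} of the introduction.

\subsection{Rigid nerves}

\begin{proof}[Proof of Corollary~\ref{c:rigid}]
An element $g\in G$ takes the panels at a chamber $x$ to the panels at $gx$, and so induces an automorphism $\varphi_x$ of the nerve. If $x$ and $y$ are $s$--adjacent, then $\varphi_x$ and $\varphi_y$ agree on $\{s\}\cup s^\perp$, since $g$ preserves parallelism of panels. By rigidity $\varphi_x=\varphi_y$. Hence $G_0$ is the kernel of a homomorphism from $G$ to a finite group. For a uniform lattice $\G\le G$, the lattice $\G\cap G_0$ has finite index in $\G$, and so has the same commensurator. The Commensurator Theorem applied to $\G\cap G_0$ gives one implication, and the Density Theorem gives the other.
\end{proof}

\subsection{Commensurators which are neither discrete nor dense}

\begin{proof}[Proof of Theorem~\ref{t:neither}]
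Let $S'=\{s_1,s_2,s_3,s_4\}$, $S''=\{s_5,s_6\}$ and $S=S'\cup S''$. Let each of $s_1,s_2$ commute with each of $s_3,s_4$, with no other commuting pairs. Then $S$ is irreducible. Choose all parameters at least $3$, in such a way that the building $X'$ of type $S'$ is a product of two regular trees admitting an irreducible uniform lattice $\Delta\le\Aut_0(X')$; see~\cite{BM}. The building $X''$ of type $S''$ is a tree.

With the evident notation, $\G_0=\G_0'*\G_0''$. The homomorphism $\G_0\to\G_0'\times\G_0''$ is a map $f\colon X\to X'\times X''$. It takes each $S'$--residue isomorphically to some $X'\times\{x''\}$, and each $S''$--residue isomorphically to some $\{x'\}\times X''$. These residues are arranged in $X$ according to the Bass--Serre tree of the free product. So, working outwards in this tree, each $\varphi\in\Aut_0(X')\times\Aut_0(X'')$ lifts through $f$ to an element of $G_0$. There is exactly one lift taking the chamber $1$ to any given chamber of $f^{-1}(\varphi(1,1))$.

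Let $\G$ be the group of all lifts of elements of $\Delta\times\G_0''$. It has finite chamber stabilizers and finitely many orbits, so it is a uniform lattice. The stabilizer of the $S'$--residue containing $1$ acts on that residue as $\Delta$. Hence $\G$ is not locally reducible, and by the Commensurator Theorem its commensurator is not dense.

On the other hand, all lifts of $(1,\psi)$ commensurate $\G$ whenever $\psi\in\Aut_0(X'')$ commensurates $\G_0''$. The group $\Aut_0(X'')$ is nondiscrete. So by Lemma~\ref{l:holonomy}(2), for each $k$ there is such an element $\psi_k\ne1$ fixing the ball of radius $k$ about the chamber $1$. The lift of $(1,\psi_k)$ which fixes $1$ is nontrivial, and fixes the ball of radius $k$ in $X$. Thus $\Comm_G(\G)$ is not discrete.
\end{proof}

\end{document}
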